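\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setitemize{itemsep=0pt}
\setenumerate{itemsep=0pt}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}{Conjecture}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BD}{\mathbb{D}}
\newcommand{\BK}{\mathbb{K}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\Fq}{\mathfrak{q}}
\newcommand{\pt}{\mathsf{p}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\TT}{\mathsf{T}}
\newcommand{\RR}{\mathsf{R}}
\newcommand{\Err}{\mathsf{E}}
\newcommand{\Diff}{\mathsf{D}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\Ft}{\widetilde{F}}
\newcommand{\ev}{\operatorname{ev}}
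\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\taut}{\mathrm{taut}}
\newcommand{\std}{\mathsf{std}}
\newcommand{\sym}{\mathsf{sym}}
\newcommand{\vir}{\mathsf{vir}}
\newcommand{\wt}{\mathsf{wt}}
\newcommand{\GW}{\mathsf{GW}}
\newcommand{\PT}{\mathsf{PT}}
\newcommand{\QMod}{\mathsf{QMod}}
\newcommand{\QJac}{\mathsf{QJac}}

\title{Holomorphic anomaly equations in positive genus\\ for the Hilbert scheme of points of a K3 surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Oberdieck conjectured that the reduced Gromov--Witten potentials of the Hilbert schemes of points of a K3 surface are quasi-Jacobi forms obeying a holomorphic anomaly equation. He proved this in genus $0$ with at most three markings. We prove both statements for primitive curve classes in every positive genus, for all Hilbert schemes and arbitrary insertions. The proof establishes the crepant resolution correspondence with the orbifold symmetric product for the basic invariants in genus $1$ and $2$. As an application, the Yau--Zaslow type formula of Cao, Oberdieck and Toda for fourfolds of $K3^{[2]}$-type becomes unconditional.
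\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
Let $X=S^{[n]}$ be the Hilbert scheme of $n$ points on a K3 surface $S$. In \cite{O}, Oberdieck proposed a description of the reduced Gromov--Witten theory of $X$ by quasi-Jacobi forms. His main theorem confirms it in genus $0$ with at most three markings. In that case the domain curve has no moduli, and the invariants can be read off from the single threefold $S\times\p^1$.

In positive genus the complex structure of the domain varies. For $n\geq2$, unmarked curves in $X$ have reduced virtual dimension $1$ in genus $1$, dimension $0$ if $(g,n)=(2,2)$, and negative dimension in all other positive genera. This paper proves Oberdieck's conjecture for all these invariants in primitive classes.

\subsection{Generating series}
We keep the notation of \cite{O}. Let $\pi:S\to\p^1$ be an elliptic K3 surface with section class $B$ and fiber class $F$. Put $W=B+F$ and $V=\{B,F\}^\perp\subset H^2(S,\BQ)$. We have
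\[ H^2(X)=H^2(S)\oplus\BQ\delta,\qquad (\delta,\delta)=2-2n,\qquad \delta\cdot A=1, \]
where $A$ is the exceptional curve class. For a tautological class $\taut$ on $\Mbar_{g,N}$ and $\gamma_i\in H^*(X)$, set
\[
F_g(\taut;\gamma_1,\ldots,\gamma_N)=\sum_{d\geq-1}\sum_{r\in\BZ}
\big\langle\taut;\gamma_1,\ldots,\gamma_N\big\rangle^X_{g,\,W+dF+rA}\,q^d(-p)^r .
\]
We omit $\taut$ if it equals $1$. Every primitive curve class on a variety of $K3^{[n]}$-type deforms to a class $W+dF+rA$, see \cite{ONL}. The non-reduced invariants in degree zero are denoted by $F_g^{\std}$.

For $x\in H^2(X)$ let $e_x$ be cup product with $x$. Let $\widetilde f_x$ be the operator, linear in $x$, for which $\widetilde f_x/(x,x)$ is the Lefschetz dual of $e_x$. Put
\[ U=\widetilde f_F,\qquad T_x=[e_x,U]\quad(x\perp W,F),\qquad \TT=\sum_a T_{e_a}T_{e^a}, \]
where $e_a,e^a$ are dual bases of $V$. The $T_x$ act on lists of insertions by the Leibniz rule. The eigenvalues of $[e_W,U]$ define the grading $\wt$. We also regard $U$ as a class on $X\times X$ with K\"unneth factors $U_1,U_2$.

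\subsection{The conjecture}
Let $\QJac_{k,m}$ be the space of quasi-Jacobi forms of weight $k$ and index $m$, with anomaly operators $\frac{d}{dG_2}$ and $\frac{d}{d\A}$ as in \cite[Sec.~2]{O}. Let $\Delta(q)$ be the modular discriminant. The equation $\frac{d}{d\A}F_g=T_\delta F_g$ is known in all genera \cite[Prop.~4.1]{O}. For primitive classes the remaining assertions are as follows.

\begin{conj}[{\cite[Sec.~8.1]{O}}]\label{conj}
Let $\gamma=(\gamma_1,\ldots,\gamma_N)$ consist of $\wt$-homogeneous classes.
\begin{enumerate}
\item[(a)] $F_g(\taut;\gamma)\in\Delta(q)^{-1}\QJac_{k,n-1}$, where $k=n(2g-2+N)+2+\sum_i\wt(\gamma_i)$.
\item[(b)] With $\taut'$ and $\taut_1\otimes\taut_2$ the pullbacks of $\taut$ under the gluing maps,
\begin{align*}
\frac{d}{dG_2}F_g(\taut;\gamma)={}&F_{g-1}(\taut';\gamma,U)
+2\!\!\sum_{\substack{g=g_1+g_2\\ \{1,\ldots,N\}=I\sqcup J}}\!\!F_{g_1}(\taut_1;\gamma_I,U_1)\,F^{\std}_{g_2}(\taut_2;\gamma_J,U_2)\\
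&-2\sum_iF_g(\psi_i\cdot\taut;\gamma_1,\ldots,U\gamma_i,\ldots,\gamma_N)-F_g(\taut;\TT\gamma).
\end{align*}
\end{enumerate}
\end{conj}

\subsection{Main results}

\begin{thm}\label{thm:main}
Conjecture~\ref{conj} holds for all $n\geq1$, all $g\geq1$ and all $N\geq0$, with arbitrary tautological classes and arbitrary insertions.
\end{thm}

Let $\Ft_g$ be the analogous series for the orbifold $[S^n/\mathfrak S_n]$, in which a variable $z$ counts additional simple branch points (Section~\ref{sec:sym}). Along with Theorem~\ref{thm:main} we prove the following crepant resolution statement.

\begin{thm}\label{thm:crc}
Under $p=e^z$ we have $F_1(\gamma)=\Ft_1(\gamma)$ for all $n\geq2$ and all $\gamma\in H^4(X)$. For $n=2$ we also have $F_2=\Ft_2$.
\end{thm}

Cao, Oberdieck and Toda \cite{COT} computed the genus $1$ and $2$ Gopakumar--Vafa invariants of fourfolds of $K3^{[2]}$-type in primitive classes, assuming Conjecture~\ref{conj} for $n=2$. Their genus $2$ result is an analogue of the Yau--Zaslow formula.

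\begin{cor}\label{cor:two}
For $n=2$, Conjecture~\ref{conj} holds for all $g$ and $N$. In particular, these formulas of \cite{COT} hold unconditionally.
\end{cor}

Two parts of the conjectures of \cite{O} are not proven here. We do not treat genus $0$ with $N\geq4$ and $n\geq3$. For imprimitive classes in positive genus our result is conditional: the Hecke operator argument of \cite[Sec.~9]{O} derives them from Theorem~\ref{thm:main} and the multiple cover conjecture of \cite{ONL}.

\subsection{Strategy of the proof}
Theorem~\ref{thm:main} reduces to the series appearing in Theorem~\ref{thm:crc}. There are three difficulties.

First, the series $\Ft_g$ pair Gromov--Witten classes of $S$ with Hurwitz cycles, which need not be tautological if $g>0$. The numerical anomaly equation for K3 surfaces of \cite{OP1} is therefore not sufficient. We lift the cases we need to cohomology, using semisimplicity of the quantum cohomology of the rational elliptic surface.

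Second, comparing $F_1$ with $\Ft_1$ amounts to a Gromov--Witten/stable pairs correspondence for $S\times E$, where $E$ moves in $\Mbar_{1,1}$. Pardon's theorem \cite{Par} applies to smooth families with primary insertions. For two particular insertions we move the count away from the nodal fibers, once with an Abel--Jacobi map and once with a Noether--Lefschetz argument.

Third, the other insertions correspond to descendents and are out of reach of \cite{Par}. We find an identity of the form
\[ (\text{error in the anomaly equation for }\gamma)=-2z\cdot(\Ft_1-F_1)(T_\delta\gamma). \]
The $q$-coefficients of the left side are Laurent polynomials in $e^z$, whereas orbifold invariants have only finitely many primes in their denominators. This forces both sides to vanish, and iterating gives all insertions.

Genus $2$ is handled by a degeneration along the exceptional divisor.

\subsection{Earlier work}
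The case $n=1$ of Conjecture~\ref{conj} is due to Maulik, Pandharipande and Thomas \cite{MPT} and to Oberdieck and Pixton \cite{OP1}. Our degenerations of $S$ come from \cite{MPT}, and the description of curves in class $B+dF$ from Bryan and Leung \cite{BL}. Nesterov \cite{N1,N2} related the Hilbert scheme and the symmetric product to families of threefolds. The crepant resolution conjecture in all genera is known for $\BC^2$ by Pandharipande and Tseng \cite{PT}, and in exceptional classes for all projective surfaces by Nesterov \cite{N3}.

Several techniques are adapted from other settings. Milanov, Ruan and Shen \cite{MRS} used Teleman's theorem to obtain cycle-valued modularity. Noether--Lefschetz theory enters the genus $1$ theory of $\mathrm{Hilb}^n(\BC^2)$ in \cite{IPT}. The use of the diagonal to detect vanishing cohomology is taken from \cite{ABPZ}.

\subsection{Plan of the paper}
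Section~\ref{sec:red} contains the reductions. Section~\ref{sec:K3} proves the anomaly equation for classes of $S$, and Section~\ref{sec:sym} transfers it to the symmetric product. Section~\ref{sec:family} compares $F_1$ and $\Ft_1$ for two insertions. Sections~\ref{sec:one} and~\ref{sec:two} conclude in genus $1$ and~$2$.

\subsection{Conventions}\label{sec:conv}
The class of a point on a surface is $\pt$, and $\Delta_Y$ is the diagonal of $Y$. A weighted partition $\big((\lambda_j,x_j)\big)_j$ stands for $\prod_j\lambda_j^{-1}\Fq_{\lambda_j}(x_j)v_\varnothing\in H^*(X)$. We put $\BK=\BC((q^{1/2}))$ and fix a $\BC$-derivation $\partial$ of $\BK$ extending $\frac{d}{dG_2}$ on $\QMod=\BC[G_2,G_4,G_6]$. It acts coefficientwise on series in $z$ and on cohomology classes.

Let $\beta$ be a curve class on a projective K3 or abelian surface of Picard rank at least two. There is a projective deformation over a smooth curve $\BD$ that meets the Noether--Lefschetz divisor of $\beta$ transversally, and only at the origin. The reduced virtual class is the virtual class of the fiberwise theory of this \emph{transversal family} \cite{MP,KT}. We use degeneration formulas, product formulas and virtual localization relative to such a base.

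\section{Reductions}\label{sec:red}

\subsection{Overview}
From now on $n\geq2$. We reduce Theorem~\ref{thm:main} to two series, prove two lemmas on expansions in $z$, and record the consequences of monodromy. We use the following facts from \cite{O}.

\begin{enumerate}
\item[(O1)] \cite[Prop.~4.1]{O}. Every $F_g(\taut;\gamma)$ is a finite sum
\[ \frac{\Theta^{2n-2}}{\Delta(q)}\sum_{i\geq0,\ j\leq n-1,\ s\leq1}f_{ijs}(q)\,\A^i\wp^j(\wp')^s,\qquad f_{ijs}\in\BQ[[q]]. \]
Its derivative in $\A$ is $F_g(\taut;T_\delta\gamma)$, and its $q$-coefficients are Laurent polynomials in $p$. If $N=0$ it is invariant under $p\mapsto p^{-1}$.
\item[(O2)] \cite[Sec.~6.3 and 8]{O}. Conjecture~\ref{conj} holds for $g=0$, $N\leq3$. The three-point series equal the relative Gromov--Witten partition functions of $S\times\p^1$.
\item[(O3)] \cite[Sec.~2]{O}. Write $D_q=q\frac d{dq}$ and $D_p=p\frac d{dp}$. On forms $f$ of weight $k$ and index $m$ we have $[\frac d{dG_2},D_q]=-2k$, $[\frac d{dG_2},D_p]=-2\frac d{d\A}$, $[\frac d{d\A},D_p]=2m$, and
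\[ \partial f=\frac{df}{dG_2}-2z\frac{df}{d\A}-2mz^2f . \]
\item[(O4)] \cite[Sec.~8.3]{O}. Conjecture~\ref{conj} is compatible with the string equation, the divisor equation, and restriction to boundary divisors of $\Mbar_{g,N}$.
\end{enumerate}

\subsection{The two basic series}
For $\gamma\in H^4(X)$ define the genus $0$ series
\[ \RR(\gamma)=F_0(\gamma,U)-\tfrac1{12}F_0(U\gamma,\Delta_X). \]

\begin{prop}\label{prop:red}
Theorem~\ref{thm:main} follows from these two statements.
\begin{enumerate}
\item[(i)] For $\gamma\in H^4(X)$, the series $F_1(\gamma)$ satisfies Conjecture~\ref{conj}(a), and
\[ \Err(\gamma):=\frac d{dG_2}F_1(\gamma)-\RR(\gamma)+F_1(\TT\gamma)=0. \]
\item[(ii)] For $n=2$ we have $F_2\in\Delta(q)^{-1}\QJac_{6,1}$ and $\frac d{dG_2}F_2=F_1(U)$.
\end{enumerate}
\end{prop}

\begin{proof}
In positive genus the invariants $F_g^{\std}$ without tautological classes vanish. The topological recursion gives $F_1(\psi_1;x)=\frac1{24}F_0(x,\Delta_X)$ for a divisor $x$. So (i) and (ii) are exactly Conjecture~\ref{conj} for these series.

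In general, remove the insertions $1$ by the string equation, pushing $\taut$ forward. The only one that cannot be removed occurs for $(g,N)=(1,1)$, where the dimension constraint forces $\taut=0$. So we may assume $\deg\gamma_i\geq1$. Both sides of the anomaly equation vanish unless
\[ \deg(\taut)+\sum_i(\deg\gamma_i-1)=(2n-3)(1-g)+1 . \]
For $g\geq2$ this leaves $(g,n)=(2,2)$ with $\taut=1$ and divisor insertions, which reduces to (ii).

For $g=1$ and $\taut=1$, the divisor equation reduces to (i). Otherwise all $\gamma_i$ are divisors and $\taut$ is a combination of boundary divisors. A separating divisor leads to genus $1$ series with $\taut=1$. The non-separating divisor leads to $F_0(\gamma_1,\ldots,\gamma_N,\Delta_X)$, which reduces to two markings. We conclude by (O2) and (O4).
\end{proof}

\subsection{Expansions in $z$}

\begin{lemma}\label{lem:crit}
Suppose that, for every $r$, the $z^r$-coefficient of $\Delta(q)F_g(\gamma)$ lies in $\QMod_{r+k}$. Then $\Delta(q)F_g(\gamma)\in\QJac_{k,n-1}$.
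\end{lemma}

\begin{proof}
The monomials $\A^i\wp^j(\wp')^s$ lie in $\QMod((z))$. We claim that they remain linearly independent at a general point of any irreducible hypersurface in $\operatorname{Spec}\QMod=\BC^3$. There $\A=\zeta(z)-2G_2z$, with $\zeta$ the Weierstrass zeta function. If $\Delta\neq0$, Legendre's relation shows that $\A$ changes by a nonzero constant under some period of $\wp$. If $\Delta=0$ and $G_4\neq0$, then $\wp$ is simply periodic, and the same holds for all but one value of $G_2$. In both cases $\A$ is transcendental over $\BC(\wp,\wp')$, which proves the claim.

By Cramer's rule, the $f_{ijs}$ in (O1) lie in the localization of $\QMod$ at each prime of height one. Hence they lie in $\QMod$, and they have the right weights by homogeneity. So $\Delta F_g(\gamma)$ is a quasi-Jacobi form with poles at most at lattice points. Translation by $\lambda\tau$ turns it into a nowhere vanishing multiple of $\Delta F_g(e^{-\lambda T_\delta}\gamma)$, which is regular at $z=0$ by (O1). Hence there are no poles.
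\end{proof}

\begin{lemma}\label{lem:denom}
Let $y\in\BQ[p^{\pm1}]$ and suppose $y(e^z)=z\sum_{b\geq0}a_bz^b/b!$ with all $a_b\in\BZ[1/M]$. Then $y=0$.
\end{lemma}

\begin{proof}
Write $y=\sum_ry_rp^r$ and $s_m=\sum_ry_rr^m$. Then $s_0=0$ and $s_m=ma_{m-1}$. For $m\geq1$ and every large prime $\ell$, Fermat's theorem gives $s_m\equiv s_{\ell m}\equiv0\pmod\ell$. So all $s_m$ vanish.
\end{proof}

\subsection{Classes in $H^4(X)$}
For $x\in H^2(S)$ put
\[ \eta=\frac{\Fq_1(\pt)\Fq_1(1)^{n-1}v_\varnothing}{(n-1)!},\qquad
Q(x)=-\frac{\Fq_2(x)\Fq_1(1)^{n-2}v_\varnothing}{2(n-2)!}. \]
The operators $T_x$ are derivations of $H^*(X)$. They satisfy $T_xW=x$, $T_xF=0$, and $T_xy=-(x,y)F$ for $y\perp W,F$.

\begin{lemma}\label{lem:span}
We have $T_\delta\eta=Q(F)$ and $T_\delta Q(F)=F^2$. The space $H^4(X)$ is spanned by $\eta$, the $Q(x)$, the class $T_\delta Q(W)$, and products of two divisors.
\end{lemma}

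\begin{proof}
We use the formulas of \cite[Sec.~3.4, 3.5]{O}. The operator $e_\delta$ joins two parts of a weighted partition or cuts one in two. The operator $U$ replaces one part $(k,x)$ by $\frac1k(k,\pi^*\pi_*x)$. The two identities follow by evaluating $T_\delta=e_\delta U-Ue_\delta$.

Omitting factors $\Fq_1(1)$, the space $H^4(X)$ is spanned by
\[ \Fq_1(\pt),\quad\Fq_2(x),\quad\Fq_1(x)\Fq_1(y),\quad\Fq_1(x)\Fq_2(1),\quad\Fq_3(1),\quad\Fq_2(1)^2, \]
as far as these exist for the given $n$. The classes $\eta$, $Q(x)$, $xy$, $x\delta$, $T_\delta Q(W)$, $\delta^2$ are triangular with respect to this list. Indeed, in $T_\delta Q(W)$ the join producing $\Fq_3(1)$ has the factor $\frac12-\frac13\neq0$, and the join producing $\Fq_2(1)^2$ has the factor $\frac12-\frac12=0$.
\end{proof}

Define $D_x$ linearly in $x\in H^2(X)$ by $D_F=1$, $D_W=D_q$, $D_\delta=D_p$, and $D_\alpha=0$ for $\alpha\in V$. The monodromy operators fixing a curve class are Zariski dense in its stabilizer in $\mathrm{SO}(H^2(X))$, see \cite[Sec.~1]{ONL}. By invariant theory there are series $a,b$ with
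\begin{equation}\label{eq:mon}
F_1(xy)=D_xD_y\,a+(x,y)\,b\quad(x,y\in H^2(X)),\qquad F_1(Q(x))=D_xF_1(Q(F))\quad(x\in H^2(S)).
\end{equation}
If we replace $U$ by $\widetilde f_u$ in $\RR(xy)$, we get an invariant trilinear form in $x,y,u$. Setting $u=F$ gives series $\rho_1,\rho_2,\rho_3$ with
\begin{equation}\label{eq:monR}
\RR(xy)=D_xD_y\,\rho_1+(x,y)\rho_2+\big((x,F)D_y+(y,F)D_x\big)\rho_3 .
\end{equation}

\section{Holomorphic anomaly equations: classes of the K3 surface}\label{sec:K3}

\subsection{Overview}
Let $R$ be a generic rational elliptic surface, and let $P=\p^1\times E_0$ for an elliptic curve $E_0$. On each $Y\in\{S,R,P\}$ we have a section class $B$, a fiber class $F$, the class $W=B+\frac12\chi(\CO_Y)F$, and the operator $U=\pi^*\pi_*$. As a class, $U$ is the pullback of the diagonal of $\p^1$.

For $Y=S,R$, let $I_Y(\gamma)\in\prod_hH^*(\Mbar_{h,N})\otimes\BK$ be the sum of the Gromov--Witten classes in degrees $\beta=B+dF$, weighted by $q^{W\cdot\beta}$. For $S$ we use the reduced class. Let $\CU I_Y(\gamma)$ be the sum of the first three terms on the right of Conjecture~\ref{conj}(b), formed with classes pushed forward to $\Mbar_{h,N}$. For $R$, the role of $F^{\std}$ is played by the series over all classes $dF$, $d\geq0$.

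Call a list $\gamma$ \emph{admissible} if its entries lie in $\{1,F,W,\pt\}$ and at most one lies in $\{W,\pt\}$. Let $\gamma'$ be obtained by replacing $W$ by $F$, with $\gamma'=0$ if $W$ does not occur. On $S$ we have $-\TT\gamma=20\gamma'$.

\begin{prop}\label{prop:K3}
For admissible $\gamma$ we have $\partial I_S(\gamma)=\CU I_S(\gamma)+20I_S(\gamma')$ in cohomology.
\end{prop}

After pairing with tautological classes, this is the anomaly equation of \cite{OP1}.

\subsection{The rational elliptic surface}

\begin{lemma}\label{lem:R}
For admissible $\gamma$ we have $\partial I_R(\gamma)=\CU I_R(\gamma)+8I_R(\gamma')$.
\end{lemma}

\begin{proof}
Let $\Omega=\sum_\beta y^{F\cdot\beta}q^{W\cdot\beta}\Omega_\beta$ be the Gromov--Witten cohomological field theory of $R$, over $\BK[[y]]$. Define $\CU\Omega$ as above, with a sum over all splittings of $\beta$. Oberdieck and Pixton \cite[Sec.~5]{OP2} prove that the numerical invariants of $\Omega$ in degree $y^k$ lie in $\Delta^{-k/2}\QMod$, and that $\Xi=\partial\Omega-\CU\Omega$ vanishes numerically. (We have set their $E_8$-variables to zero.)

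The operator $\CU$ is an infinitesimal $R$-matrix action \cite[App.~A]{OP2}, and $\partial$ is a derivation. Hence $\Omega+\epsilon\Xi$ satisfies the splitting axioms modulo $\epsilon^2$. It satisfies the string equation since $U1=0$, and the divisor equation for $c_1(R)=F$ since $[e_F,U]=0$. Moreover $\Xi$ has the same cohomological degrees as $\Omega$. So $\Omega+\epsilon\Xi$ is a homogeneous theory with flat unit. Since $H^*(\Mbar_{0,N})$ is spanned by strata, it agrees with $\Omega$ in genus $0$.

The quantum cohomology of $R$ is generically semisimple \cite{Bay}. Shift both theories to a generic formal point $t\in H^*(R)$; the divisor coordinates of $t$ restore all Novikov variables. We obtain semisimple theories over $k[\epsilon]/\epsilon^2$, where $k$ is an algebraic closure of the fraction field of $\BK[[y,t]]$. Such a homogeneous theory is determined by its genus $0$ part \cite{Tel}; see \cite[Sec.~1]{PT} for complete local coefficient rings. Hence $\Xi=0$.

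Now take the coefficient $\Omega_1$ of $y^1$. Each class of degree one over $\p^1$ is the translate of some $B+dF$ by a unique $\alpha\in E_8(-1)$. Translation sends $W$ to $W+\alpha-\frac12(\alpha,\alpha)F$ and fixes $1$, $F$, $\pt$ and $U$. Summing over $\alpha$ gives
\[ \Omega_1(\gamma)=E_4\,I_R(\gamma)+(D_qE_4)\,I_R(\gamma'), \]
and the same formula with $\CU$ applied. The lemma follows from $\partial D_qE_4=-8E_4$.
\end{proof}

\subsection{Relative classes}\label{sec:rel}
Consider the same series relative to a smooth fiber. Let $\omega\in H^2(E_0)$ be the point class. Write $J_R$ for the series of $R$ with weight $1$ at the relative marking, and $J_P$ for the series of $P$ with weight $\omega$. Let $\star$ denote gluing at the relative markings, summed over genera and distributions of markings. We place two auxiliary markings with insertion $F$ on every piece. This makes all curves stable, and the divisor equation removes them at the end. The degeneration formulas of \cite{Li} and \cite[Thm.~20]{MPT} read
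\begin{equation}\label{eq:deg}
I_S=J_R\star J_R,\qquad I_R=J_R\star J_P,\qquad I_P=J_P\star J_P .
\end{equation}
Here $I_P$ is the series of $P$ in which the horizontal component is required to lie over $0\in E_0$. The insertions $1$ and $W$ lift to both pieces, while $F$ and $\pt$ may be placed on either one.

Define $\CU J_Y$ using the relative diagonal of $(\p^1,\infty)$. When the base degenerates, its diagonal specializes to the sum of the two relative diagonals \cite{ABPZ}. Therefore $\CU$ obeys the Leibniz rule in \eqref{eq:deg}.

\begin{lemma}\label{lem:P}
For admissible $\gamma$ we have $\partial J_P(\gamma)=\CU J_P(\gamma)-2J_P(\gamma')$.
\end{lemma}

\begin{proof}
Write $J^v$ for the series of $P$ with relative weight $v$, so that $J_P=J^\omega$. Write $K^{v,w}$ for the rubber series. The anomaly equation of an elliptic curve holds in cohomology \cite{OP1}. By the product formula, so does the relative equation of \cite[Sec.~4]{OP2} for $P$; compare \cite[Sec.~7.5]{O}. In degree one over the base it says
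\[ \partial J^\omega=\CU J^\omega+2J^1\star K^{1,\omega}-2\psi^{\mathrm{rel}}J^1 . \]
The boundary expression for the relative cotangent class is
\[ \psi^{\mathrm{rel}}J^1=J^1\star K^{\omega,1}+J^\omega\star K^{1,1}. \]
The two relative markings of the rubber have the same image in $E_0$, so $K^{\omega,1}=K^{1,\omega}$ and $K^{\omega,\omega}=0$. It remains to show $J^\omega\star K^{1,1}=J^\omega(\gamma')$.

By translation along $E_0$, the class $K^{1,1}$ vanishes unless a marking with insertion $W$ lies in the rubber. In that case translation moves the point condition from this marking to the relative marking. We obtain the part of $J^\omega$ on which the marking lies in the rubber and has insertion $1$. This is the divisor $\ev^*F$, with $F$ represented by the relative fiber.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:K3}]
Put $\varepsilon(\gamma)=\partial J_R(\gamma)-\CU J_R(\gamma)-10J_R(\gamma')$. Lemmas~\ref{lem:R} and~\ref{lem:P} give $\varepsilon\star J_P=0$. Place all entries $F$ and $\pt$ of $\gamma$ on $R$, and induct on the genus and the number of markings. The only remaining term is $\varepsilon(\gamma)$ with a three-pointed sphere attached. Attaching this sphere is a section of a forgetful map, so $\varepsilon(\gamma)=0$. Now apply $I_S=J_R\star J_R$.
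\end{proof}

\section{Holomorphic anomaly equations: the symmetric product}\label{sec:sym}

\subsection{Overview}
We define the series $\Ft_g$ and relate them to families of threefolds. We then prove an anomaly equation for them and control their denominators.

\subsection{Definition}
Let $\lambda_1,\ldots,\lambda_N$ be weighted partitions of $n$. Let $H$ be the smooth stack of twisted degree $n$ covers $\Sigma\to C$ of stable $N$-pointed curves of genus $g$ \cite{ACV}. The covers may be disconnected. They are branched only over the markings, with profiles $\lambda_i$ and labeled preimages. Let $\sigma$ send a cover to the pointed curve $\Sigma$.

On the moduli space of disconnected curves define $I^\bullet$ as follows. Take $I_S$ on one component and the standard degree zero classes of $S$ on the others, with the weights of the $\lambda_i$ as insertions. Then sum over the choice of component. Put
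\[ \langle\lambda_1,\ldots,\lambda_N\rangle^{\sym}_g=(-1)^{\frac12\sum_i(n-\ell(\lambda_i))}\int_H\sigma^*I^\bullet,\qquad
\Ft_g(\gamma)=\sum_{b\geq0}\frac{z^b}{b!}\langle\gamma,\underbrace{\delta,\ldots,\delta}_b\rangle^{\sym}_g . \]
A twisted map to $[S^n/\mathfrak S_n]$ is a cover together with a map $\Sigma\to S$. So, up to the displayed sign, the brackets are the reduced orbifold invariants \cite{Beh,Cos}. They satisfy the splitting axiom with the diagonal $\Delta_X$. The series $\Ft_g$ satisfy the divisor equation for all of $H^2(X)$, with $D_\delta=\frac d{dz}$.

We also need the brackets $\langle\cdots\rangle^{\std}$, in which every component carries the standard class. The standard classes of $S$ lie in $H^0$ of the moduli space of curves. Hence
\begin{equation}\label{eq:std}
\langle\cdots\rangle_g^{\std}=0\ \text{ unless }(g,N)=(0,3),\qquad\langle\gamma_1,\gamma_2,\gamma_3\rangle_0^{\std}=\int_X\gamma_1\gamma_2\gamma_3 ,
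\end{equation}
where the last equality is \cite{LS,FG}.

\begin{prop}\label{prop:wall}
For $(g,N)=(0,3)$ or $(1,1)$, the series $\Ft_g$ equals the reduced relative Gromov--Witten partition function of the family $S\times\mathcal C_{g,N}\to\Mbar_{g,N}$, normalized as in \cite[Sec.~6.2]{O}. In particular $\Ft_0=F_0$ for three markings.
\end{prop}

\begin{proof}
By Nesterov's Gromov--Witten/Hurwitz wall-crossing \cite{N2}, the family invariants are the orbifold invariants with any number of extra insertions $I_+(-\psi)$. Here $I_+(t)$ is the polynomial part of a localization vertex on $S\times\p^1$. The term of a single simple branch point is excluded from it, being recorded by $z$. The proof is by localization on a master space, and the surface enters through the obstruction theory $R\pi_*f^*T_S$. We apply it to the fibers of a transversal family, chosen so that the curve class is not a sum of two effective classes. Exactly one factor of each term is then reduced.

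The standard part of $I_+$ is homogeneous of degree $1$. A component of $\Sigma$ of genus at least $2$ contributes zero. A component of genus $1$ contributes a point class, and one with several relative markings contributes a diagonal; both have degree at least $2$. A rational component with a single relative marking of order $k$ has degree $k-1$. Only the excluded term is left, so the standard part is zero.

The reduced part has degree $0$, so it is a multiple of $1$ without $\psi$-classes. It contributes zero by \eqref{eq:std}. The last claim follows from (O2).
\end{proof}

\subsection{The anomaly equation}
A class in $H^*(X)$ is \emph{admissible} if it is a combination of weighted partitions with admissible lists of weights.

\begin{prop}\label{prop:symHAE}
For admissible $\gamma\in H^4(X)$ we have
\begin{align*}
\partial\Ft_1(\gamma)&=\RR(\gamma)-\Ft_1(\TT\gamma)-2z\Ft_1(T_\delta\gamma)-2(n-1)z^2\Ft_1(\gamma),\\
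\partial\Ft_2&=\Ft_1(U)-2(n-1)z^2\Ft_2 .
\end{align*}
\end{prop}

\begin{proof}
Rewrite Proposition~\ref{prop:K3} using the boundary divisors and $\psi$-classes of the moduli space of stable curves. The correction terms are multiples of standard classes. They lie in $H^0$ and integrate to zero over $H$, since $\dim H>0$. The standard classes themselves are annihilated by $\CU$: this is an identity of divisor classes, checked on $\Mbar_{0,4}$ and $\Mbar_{1,1}$. They also vanish on the lists $\gamma'$. So under $\int_H\sigma^*$ the equation holds for $I^\bullet$, with boundary term the sum over all oriented nodes of $\Sigma$.

We pull it back to $H$. At a preimage of order $k$ of the $i$-th marking, the cotangent class is $\psi_i/k$. This produces the action of $U$ on weighted partitions. Over a node of $C$ with profile $(k,k_1,\ldots,k_m)$, the smoothing parameter of $C$ is the $k$-th power of that of the first node of $\Sigma$. So that node contributes the usual gluing term divided by $k$, with weight $U$ on the first part. The resulting insertion is
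\[ \sum(-1)^{n-m-1}\frac{k_1\cdots k_m}{m!}\,\big((k,U_1),(k_i,\Delta_{S,1})_i\big)\boxtimes\big((k,U_2),(k_i,\Delta_{S,2})_i\big). \]
By \cite[Sec.~8.4]{O} this is the class $U$ on $X\times X$. Thus the brackets $\langle\cdots\rangle^{\sym}$ satisfy the equation of Conjecture~\ref{conj}(b).

We have $U\delta=0$ and $U(\delta^2)=(2-2n)F$. By \eqref{eq:std}, the separating term has the pair $\{\gamma,\delta\}$ or a pair $\{\delta,\delta\}$ on the standard component. After summing over $b$ it gives
\[ 2z\Ft_1(U(\delta\gamma))-2(n-1)z^2\Ft_1(\gamma). \]
By the topological recursion on $\Mbar_{1,1+b}$, the $\psi$-term gives
\[ -\tfrac1{12}\Ft_0(U\gamma,\Delta_X)-2z\Ft_1(\delta\cdot U\gamma). \]
Adding $\Ft_0(\gamma,U)-\Ft_1(\TT\gamma)$ and using $\Ft_0=F_0$ proves the first formula. In genus $2$, only the non-separating term and the pairs $\{\delta,\delta\}$ occur.
\end{proof}

\subsection{Denominators}

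\begin{lemma}\label{lem:int}
Fix $d$ and $\gamma\in H^4(X,\BQ)$. There is an integer $M$ such that the coefficient of $q^dz^b/b!$ in $\Ft_1(\gamma)$ lies in $\BZ[1/M]$ for all $b$.
\end{lemma}

\begin{proof}
The coefficient is an integral over the stack of twisted stable maps of genus $1$ and degree $W+dF$, with $1+b$ ordered markings. Consider the automorphism group of such a map. Its image in the automorphism group of the stabilized pointed curve has order dividing $24$. The number of components contracted by stabilization, and their degrees, are bounded in terms of $d$. Automorphisms acting trivially on the coarse curve involve only primes at most $n$. So the primes dividing the orders of stabilizers are bounded independently of $b$.

Let $M$ be divisible by these primes, by $n!$, and by the denominators of $\gamma$. With coefficients in $\BZ[1/M]$, the stacks involved have the same homology as their coarse spaces. The class of the cone, the Thom class of the obstruction bundle, the insertions and the degree map are then all defined over $\BZ[1/M]$.
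\end{proof}

\section{The family of threefolds $K3\times E$}\label{sec:family}

\subsection{Overview}
This section proves the following comparison.

\begin{thm}\label{thm:compare}
Let $\gamma=\eta$, or $\gamma=\alpha^2$ with $\alpha\in V$. Then $F_1(\gamma)=\Ft_1(\gamma)$, and the $z^r$-coefficient of $\Delta(q)F_1(\gamma)$ lies in $\QMod_{r+4}$.
\end{thm}

By monodromy it suffices to treat one $\alpha$ with $(\alpha,\alpha)\neq0$. All partition functions are normalized so that the Gromov--Witten/stable pairs correspondence is an equality under $p=e^z$. We use this case of the main result of \cite{Par}.

\begin{thm}[Pardon]\label{thm:Pardon}
Consider a smooth projective family of threefolds with nef anticanonical class, over a point or a smooth curve. Let $\mathcal Z$ be a compact open subset of the space of $1$-cycles in its fibers. For any insertion in $H^*(\mathcal Z)$, the Gromov--Witten and stable pairs partition functions of the family agree.
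\end{thm}

\subsection{Absolute invariants}
Let $\CE\to\Gamma\cong\p^1$ be a rational elliptic surface with $12$ nodal fibers and zero section $o$. Its Hodge class $\lambda$ has degree $1$, and $\Gamma\to\Mbar_{1,1}$ has degree $24$.

For $Y=S$ or $P$ we count curves in the fibers of $Y\times\CE\to\Gamma$, using expansions at the nodal fibers \cite{Li,LW}. The curves have class $B+dF$ on $Y$ and degree $n\geq0$ over the elliptic curve. Each has a unique component dominating the base of $Y$, which we call the \emph{spine}. For $S$ we use the reduced class. For $P$ we insert the condition that the spine lies over $0\in E_0$.

For $*\in\{\GW,\PT\}$, let $\langle D\rangle_Y^*$ be the partition function with primary insertion $D$, where a variable $\tilde q$ records $n$. Let $Z_Y^*$ be the partition function of one general fiber with insertion $\tau_0(F\cdot o)$. This counts curves up to translation. Theorem~\ref{thm:Pardon} gives $Z_Y^{\GW}=Z_Y^{\PT}$, using a transversal family if $Y=S$. Put
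\[ D_\eta=\tau_0(\pt\cdot o),\qquad D_{\alpha^2}=\tau_0(\alpha\cdot o)^2 . \]

\begin{lemma}\label{lem:abs}
For $\gamma\in\{\eta,\alpha^2\}$ there is a series $k_\gamma$ such that
\[ \big[\langle D_\gamma\rangle_S^{\PT}\big]_{\tilde q^n}=24F_1(\gamma)+e(X)k_\gamma,\qquad
\big[\langle D_\gamma\rangle_S^{\GW}\big]_{\tilde q^n}=24\Ft_1(\gamma)+e(X)k_\gamma . \]
The $z^r$-coefficient of $\Delta(q)k_\gamma$ lies in $\QMod_{r+4}$.
\end{lemma}

\begin{proof}
Degenerate $\CE$ to the normal cone of $o$, which avoids the nodes. The new component is a $\p^1$-bundle over $\Gamma$, glued along a section $o_\infty$. Move $D_\gamma$ to the opposite section $o_0$. In either theory the reduced degeneration formula has two terms.

In the first term the bundle carries the standard class. Only trivial covers contribute there: for stable pairs by the cosection of \cite{N1}, and for stable maps because the weights already have total degree $2$. So the bundle produces the relative insertion $\gamma$. By Proposition~\ref{prop:wall}, the Gromov--Witten term is $24\Ft_1(\gamma)$. By the reduced quasimap wall-crossing \cite{N1}, the stable pairs term is $24F_1(\gamma)$ plus degree zero genus $1$ invariants of $X$ with $\gamma$ among the insertions. These vanish since $\gamma\cdot c_{2n}(X)=0$.

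In the second term $\CE$ carries the standard class, which gives $c_{2n}(X)$ in both theories. So this term is $e(X)k_\gamma$, where $k_\gamma$ is the reduced invariant of the bundle with insertion $D_\gamma$ and relative condition $(1,\pt)^n$. Write $o_0=o_\infty\pm f$, with $f$ a fiber of the bundle.

The class $\alpha$ has degree zero on every component of our curves. Hence $\tau_0(\alpha f)=0$, and $\tau_0(\alpha o_\infty)$ multiplies the relative condition by $\alpha$. So $k_{\alpha^2}=0$.

Apart from a vanishing product with the relative condition, $\tau_0(\pt\,o_\infty)$ is supported on the rubber. The rest of the bundle then has no insertion. For degree reasons its class is $[X\times\Gamma]$ in the standard case and $0$ in the reduced case. The rubber does not vary over $\Gamma$, so this contribution is zero. Thus $k_\eta$ is, up to sign, the invariant $\langle(1,\pt)^n\,|\,\tau_0(\pt)\rangle$ of the fixed pair $(S\times\p^1,S_\infty)$. It is the same in both theories by \cite[Thm.~1.2]{OM}.

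By the product formula and \cite{FP}, its genus $h$ part is a tautological integral on $S$ with $n+1$ point insertions. By \cite{MPT} it lies in $\Delta^{-1}\QMod_{2h+2n+2}$. It occurs with $z^{2h-2+2n}$, as required.
\end{proof}

\subsection{The Abel--Jacobi map}

\begin{prop}\label{prop:AJ}
$\langle D_{\alpha^2}\rangle_S^{\GW}=\langle D_{\alpha^2}\rangle_S^{\PT}$.
\end{prop}

\begin{proof}
Choose $S$ with $24$ nodal fibers and with $\alpha=c_1(L)$ algebraic. Let $M$ be the moduli space in either theory, and let $\nu:\mathcal C\to M$ be its expanded elliptic curve. There is a line bundle $\CL$ on $\mathcal C$ with $o^*c_1(\CL)=\tau_0(\alpha\cdot o)$. For a pair $(\mathcal F,s)$ it is the determinant of the pushforward of $\mathcal F\otimes(L-\CO)$. For a map it is the norm of the pullback of $L$. It has degree zero on all components of the fibers of $\nu$. So it defines a morphism
\[ \mathrm{AJ}:M\to\Pic^0(\CE/\Gamma), \]
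and $\nu_*c_1(\CL)^2=\mathrm{AJ}^*\theta$ for a fixed divisor class $\theta$.

The space $M$ is the base change to $\Gamma$ of a space over $\Mbar_{1,1}$. Forgetting $o$ exhibits the latter as the universal curve over the moduli space with unmarked genus $1$ target, and the virtual class is pulled back. Since $\tau_0(F\cdot o)$ has degree one on the fibers of this curve,
\[ \int_{[M]^{\vir}}\tau_0(\alpha\cdot o)^2=\int_{[M]^{\vir}}\tau_0(F\cdot o)\,\mathrm{AJ}^*\theta . \]

The image of $\mathrm{AJ}$ is proper, and we claim that it is finite over $\Gamma$. At a nodal fiber this holds because $\Pic^0=\mathbb G_m$ is affine. Let $E$ be a smooth fiber. The spine contributes zero to $\mathrm{AJ}$. A component in $\pi^{-1}(t)\times E$ contributes the image of $L|_{\pi^{-1}(t)}$ under a homomorphism $\Pic^0(\pi^{-1}(t))\to\Pic^0(E)$. This is zero unless $\pi^{-1}(t)$ is isogenous to $E$. So $\mathrm{AJ}$ takes countably many values over $E$, hence finitely many.

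The $1$-cycle $\mathrm{AJ}_*(\tau_0(F\cdot o)\cap[M]^{\vir})$ is therefore determined by its multiplicities over a general point of $\Gamma$. Each multiplicity is a reduced invariant of $S\times E$, restricted to the open and closed set of cycles with a given value of $\mathrm{AJ}$. Apply Theorem~\ref{thm:Pardon} to a transversal family of $S$.
\end{proof}

\subsection{The product surface}
Take $Y=P$. The components other than the spine lie in copies of the surface $E_0\times E$. Their total class is $\kappa=(d,n,\varphi)$, where $\varphi:\Pic^0(E)\to\Pic^0(E_0)$ is the induced homomorphism. If $E$ is nodal then $\varphi=0$. For fixed $d$ and $n$ there are finitely many pairs $(E,\varphi)$ with $\varphi\neq0$, since $\deg\varphi\leq dn$.

\begin{lemma}\label{lem:NL}
Let $\varphi=0$ and $\kappa\neq0$. In both theories the virtual class is $-\lambda\cap[M]'$, where the restriction of $[M]'$ to a smooth fiber is the reduced class of $\p^1\times E_0\times E$.
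\end{lemma}

\begin{proof}
\emph{Stable pairs.} Let $I=[\CO\to\mathcal F]$ be a pair, and let $E[l]$ be the expanded curve. The pushforward of $\mathcal F$ to $E_0\times E[l]$ is perfect, since $\mathcal F$ is flat over $E[l]$ near the nodes. Its determinant defines a morphism from the derived moduli space to the derived relative Picard stack \cite{STV}. Where $\varphi=0$, the truncation of the target is $\Pic(E_0)\times\Pic(E[l])$. This is smooth over the stack of expansions, with obstruction bundle $H^2(\CO)$ of Euler class $-\lambda$.

The induced map $\operatorname{Ext}^2(I,I)_0\to H^2(\CO)$ is the semiregularity map. It is Serre dual to the component of the Atiyah class of $I$ along $\p^1$. Since $\kappa\neq0$, the support contains a curve in some fiber $\{t=0\}$. At its generic point $I$ is an ideal. If $m$ is minimal with $t^m\in I$, then $\partial_tt^m\notin I$. So this component of the Atiyah class is nonzero, and the map on obstructions is onto. The morphism is thus quasi-smooth. Take for $[M]'$ the virtual pullback of the fundamental class of the truncation.

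\emph{Stable maps.} The fiberwise logarithmic $2$-form on $E_0\times E[l]$ defines a cosection with values in the dual Hodge line. It is surjective because $\kappa\neq0$, and it vanishes on deformations of the domain \cite{KL}. On the Kodaira--Spencer class of $\Gamma$ it is the pairing
\[ H^0(\Omega_{E_0})\otimes H^1(\CO_{E[l]})\to H^1(\omega_\Sigma). \]
This is the differential of the homomorphism $\Pic^0(E[l])\to\Pic^0(\Sigma)\to\Pic^0(E_0)$ of semiabelian schemes over $M$. The homomorphism vanishes on closed fibers, hence identically by rigidity. So the cosection descends to the absolute obstruction sheaf. By \cite{KL} the cone is supported in its kernel, which gives the formula.
\end{proof}

\begin{prop}\label{prop:P}
$\langle D_\eta\rangle_P^{\GW}=\langle D_\eta\rangle_P^{\PT}$.
\end{prop}

\begin{proof}
Represent $\pt$ by a point off $\p^1\times\{0\}$. Then only classes $\kappa\neq0$ contribute. The cycles with $\varphi\neq0$ form a compact open set over the smooth locus of $\CE\to\Gamma$, so Theorem~\ref{thm:Pardon} applies to them. For $\varphi=0$, Lemma~\ref{lem:NL} gives minus the reduced invariant of one smooth fiber. Apply Theorem~\ref{thm:Pardon} to a transversal family of $E_0\times E$. In both cases the condition on the spine is pulled back from the space of cycles.
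\end{proof}

\subsection{A degeneration of stable pairs}

\begin{prop}\label{prop:ratioPT}
$\langle D_\eta\rangle_S^{\PT}\,Z_P^{\PT}=Z_S^{\PT}\,\langle D_\eta\rangle_P^{\PT}$.
\end{prop}

\begin{proof}
Let $Y=S$ or $P$. Degenerate $Y$ to the normal cone of a smooth fiber $E_0$, that is $Y\rightsquigarrow Y\cup P$. Both $Y$ and the elliptic curve now have expansions, so we first construct the moduli space.

\emph{Step 1: The moduli space.} Consider stable pairs of the given class on products $Y[k]\times E[l]$ of expansions, subject to three open conditions.
\begin{enumerate}
\item[(a)] Near the nodes of $E[l]$, the pair is the structure sheaf of a subscheme which is flat over $E[l]$ and avoids the singular locus of $Y[k]$.
\item[(b)] Near the nodes of the base of $Y[k]$, it is the structure sheaf of a section over this base.
\item[(c)] Its automorphism group is finite.
\end{enumerate}
The spine is contracted in $E[l]$. Indeed, its point over a general $t$ in a component of the base is a smooth point $c(t)\in E[l]$. The class of $\CO(c(t))$ extends to a morphism $\p^1\to\Pic(E[l])$, which is constant, and this class determines $c(t)$. So the pair is the structure sheaf of (zero section)$\times\{c\}$, except over finitely many points of the base. We call these points \emph{defects}. As in \cite{LW}, the numbers of defects and of bubbles are bounded by the numerical class.

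We check the valuative criterion of properness, allowing finite base change. The defects of the generic pair are sections of the base curve. There is a unique expansion of the base in which they specialize to smooth points and each bubble receives one. The generic pair also defines a map from the elliptic curve to the Hilbert scheme of $n$ points lying over the defects. Take its stable limit, marking $o$ and the points where the pair is not a flat subscheme. Then contract the rational trees attached to the genus $1$ core. This gives an expansion of the elliptic curve.

On the product of these two expansions the pair has a unique flat limit as a stable pair. Near both kinds of nodes we already have a flat extension of the form (a) or (b). Limits of stable pairs are unique locally, so the limit agrees with this extension. Every bubble carries a defect, a marked point or a positive degree, which gives (c). Conversely, (a)--(c) force both choices of expansion. So the moduli space is proper over the base of the degeneration.

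By (a) and (b) the complex $I$ is perfect. Thus $R\mathcal Hom(I,I)_0$ defines a perfect obstruction theory relative to the product of the two stacks of expansions. For $Y=S$ we reduce it by the semiregularity map to $H^2(\CO_S)$, as in \cite{MPT}.

\emph{Step 2: The special fiber.} In the stack of expansions of $Y$, the special fiber is the sum of the gluing divisors. So the virtual class specializes to a sum over splittings of the pair into a $Y$-part and a $P$-part. The parts are glued at one point of $E_0\times E[l]$ and share the expansion $E[l]$.

Put the point insertion on $P$, off the zero section. Then the $P$-part has vertical class $\kappa=(d,n,\varphi)\neq0$. If $\varphi\neq0$, the term lies over smooth fibers of $\CE$. If $\varphi=0$, apply the first half of the proof of Lemma~\ref{lem:NL} to the $P$-part. Its Atiyah class along the base vanishes near the gluing point, so it extends by zero to the $Y$-part. For $Y=S$ it is independent of the class dual to the first reduction, because that class translates the spine along $E[l]$ and is nonzero on the $Y$-part. So the term is $-\lambda$ times a reduced class, and it can be computed on one smooth fiber.

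Over smooth fibers of $\CE$ the usual gluing formula \cite{LW,MPT} applies. The $Y$-part has no insertion. Its class pushes forward to a $2$-cycle supported on $\{0\}\times\CE$. This is $Z_Y^{\mathrm{rel}}$ times the fundamental class, where $Z^{\mathrm{rel}}_Y$ is the relative version of $Z_Y^{\PT}$. Therefore
\[ \langle D_\eta\rangle_Y^{\PT}=Z_Y^{\mathrm{rel}}\cdot\Phi \]
with $\Phi$ independent of $Y$. The degeneration formula on a single fiber gives $Z_Y^{\PT}=Z_Y^{\mathrm{rel}}Z_P^{\mathrm{rel}}$. The proposition follows.
\end{proof}

\subsection{The Gromov--Witten side}
Let $K=(K_h)_h$ be a series of classes on $\Mbar_{h,m}$, with some markings declared active. Put
\[ \langle K\rangle=\sum_{h,n}(-z^2)^h\tilde q^{\,n}\int_{[\Mbar_{h,m}(\CE/\Gamma,n)]^{\vir}}K_h\prod_{i\text{ active}}\ev_i^*(o). \]
By the product formula \cite{Beh,Herr}, the connected invariants of $Y\times\CE$ are the $\langle I_Y(\gamma)\rangle$, up to a power of $z$ and a sign. Relative and auxiliary markings are never active.

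\begin{lemma}\label{lem:remove}
For $Y=R,P$ there is a series $\zeta_Y$, computed on a smooth fiber of $\CE$, such that $\langle J_Y\star K\rangle=\zeta_Y\langle K\rangle$ whenever $J_Y$ has only auxiliary markings. We have $\zeta_P=1$, and $\zeta_S:=\zeta_R^2$ is the connected series of $S\times E$ modulo translation.
\end{lemma}

\begin{proof}
Give $\CE$ the logarithmic structure of its singular fibers. A separating node of the domain has contact order zero, by balancing. So maps with such a node form the logarithmic fiber product over $\CE$ of the moduli spaces of the two sides. After a logarithmic modification $\CE'\to\CE$ and subdivisions of both spaces, its virtual class is an ordinary intersection product on $\CE'$, see \cite{Herr,Ran}. The side carrying $J_Y$ has dimension $2$. It pushes forward to a multiple $\zeta_Y[\CE']$, and the multiple can be read off at a general point.

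By \eqref{eq:deg}, $\zeta_R^2$ and $\zeta_P^2$ are the connected series of $S\times E$ and $P\times E$. For $P\times E$, classes with $\kappa\neq0$ contribute zero by the cosection. For $\kappa=0$ and $h>0$ the integrand contains $\lambda_h^2=0$. So $\zeta_P=1$.
\end{proof}

Disconnected invariants differ from these in a simple way. For $S$, every further component is an unramified genus $1$ cover carrying $c_2(S)$. It takes no insertion, and these components contribute the factor $\prod_k(1-\tilde q^k)^{-24}$. For $P$, further components contribute nothing. Without insertion they give a vanishing standard invariant of $\p^1\times E_0\times E$. With the insertion $\pt$ they carry a factor $\lambda_h$ from $\p^1$. This factor vanishes if the map to $E_0$ is non-constant, and it is squared otherwise.

\begin{prop}\label{prop:ratioGW}
We have $\langle D_\eta\rangle_S^{\GW}Z_P^{\GW}=Z_S^{\GW}\langle D_\eta\rangle_P^{\GW}$. For $\gamma\in\{\eta,\alpha^2\}$, the genus $h$ coefficients of $\langle D_\gamma\rangle_S^{\GW}$ lie in $\Delta(q)^{-1}\QMod_{2h+2}$.
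\end{prop}

\begin{proof}
By \eqref{eq:deg}, the surfaces $Y=S,R,P$ degenerate to $Y_1\cup Y_2$ with
\[ (Y_1,Y_2)=(R,R),\quad(R,P),\quad(P,P). \]
In each case $\zeta_Y=\zeta_{Y_1}\zeta_{Y_2}$. Insert a copy of $P$ between $Y_1$ and $Y_2$ and put $\pt$ on it. Lemma~\ref{lem:remove} gives
\begin{equation}\label{eq:point}
\langle I_S(\pt)\rangle=\zeta_S\,\langle I_P(\pt)\rangle ,
\end{equation}
which proves the first claim.

For the second insertion write $\Delta_Y=\Delta'+\Delta_Y''$, where
\[ \Delta'=1\otimes\pt+\pt\otimes1+W\otimes F+F\otimes W . \]
Call a function of $Y$ \emph{additive} if it has the form $u(Y_1)+u(Y_2)$. The class $I_Y(\Delta_Y)$ is the pullback of $I_Y$ under the non-separating gluing map $\iota$. It therefore equals $\iota^*J_{Y_1}\star J_{Y_2}+J_{Y_1}\star\iota^*J_{Y_2}$. By Lemma~\ref{lem:remove}, $\langle I_Y(\Delta_Y)\rangle/\zeta_Y$ is additive. In each term of $\Delta'$ we can put the factor $\pt$ or $F$ on the middle copy of $P$. Then at most one of $Y_1,Y_2$ has an insertion, so $\langle I_Y(\Delta')\rangle/\zeta_Y$ is additive as well. Hence
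\[ \frac{\langle I_S(\Delta''_S)\rangle}{\zeta_S}+\langle I_P(\Delta_P'')\rangle=2\,\frac{\langle I_R(\Delta_R'')\rangle}{\zeta_R}. \]

By monodromy there is a series $c$ with $\langle I_S(\alpha,\alpha')\rangle=(\alpha,\alpha')\,c$ for $\alpha,\alpha'\in V$. Since $V$ has rank $20$, the first term is $20c/\zeta_S$. The lattice $E_8(-1)\subset H^2(R)$ lifts to a sublattice of $V$ supported on $Y_1$. So the right side is $16c/\zeta_S$, again by Lemma~\ref{lem:remove}. We get
\begin{equation}\label{eq:wick}
c=-\tfrac14\,\zeta_S\,\langle I_P(\Delta_P'')\rangle ,
\end{equation}
where $\Delta_P''$ is the odd part of the diagonal.

By \cite{OP1}, the genus $h$ classes of $E_0$ are quasi-modular in cohomology, of weight $2h-2$ plus the total real degree of the insertions. By the product formula for $J_P\star J_P$, the genus $h$ parts of $I_P(\pt)$ and $I_P(\Delta_P'')$ thus have weight $2h+2$. Also by \cite{OP1}, the genus $h$ part of $\zeta_S$ has coefficients in $\Delta^{-1}\QMod_{2h}$. Now use \eqref{eq:point} and \eqref{eq:wick}.
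\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compare}]
Propositions~\ref{prop:AJ}, \ref{prop:P}, \ref{prop:ratioPT} and~\ref{prop:ratioGW} give $\langle D_\gamma\rangle^{\GW}_S=\langle D_\gamma\rangle^{\PT}_S$ for both insertions. Genus $h$ occurs with $z^{2h-2}$. Both claims now follow from Lemma~\ref{lem:abs} and Proposition~\ref{prop:ratioGW}.
\end{proof}

\section{Holomorphic anomaly equations: genus one}\label{sec:one}

\subsection{Overview}
We prove statement (i) of Proposition~\ref{prop:red} and the genus $1$ part of Theorem~\ref{thm:crc}.

\subsection{Quasi-Jacobi form property}
By Theorem~\ref{thm:compare} and Lemma~\ref{lem:crit}, the series $F_1(\eta)$ and the series $b$ of \eqref{eq:mon} lie in $\Delta^{-1}\QJac_{4,n-1}$. Applying $\frac d{d\A}$ and Lemma~\ref{lem:span}, we get
\[ F_1(Q(F))\in\Delta^{-1}\QJac_{3,n-1},\qquad a=F_1(F^2)\in\Delta^{-1}\QJac_{2,n-1}. \]
Equation \eqref{eq:mon} now gives Conjecture~\ref{conj}(a) for all $xy$ and all $Q(x)$. One more derivative in $\A$ gives it for $T_\delta Q(W)$. These classes and $\eta$ span $H^4(X)$.

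\subsection{The anomaly equation}
Put $\Diff(\gamma)=\Ft_1(\gamma)-F_1(\gamma)$. Since $T_\delta$ commutes with $U$ and $\TT$, (O1) gives
\begin{equation}\label{eq:ErrA}
\Err(T_\delta\gamma)=\frac d{d\A}\Err(\gamma).
\end{equation}

\begin{prop}\label{prop:boot}
Let $\gamma\in H^4(X,\BQ)$ be admissible, with $\Diff(\gamma)=\Diff(\TT\gamma)=0$. Then $\Err(\gamma)=0$ and $\Diff(T_\delta\gamma)=0$.
\end{prop}

\begin{proof}
Compute $\partial F_1(\gamma)=\partial\Ft_1(\gamma)$ in two ways, by (O3) and by Proposition~\ref{prop:symHAE}. This gives
\[ \Err(\gamma)=-2z\,\Diff(T_\delta\gamma). \]
Take the coefficient of $q^d$. The left side lies in $\BQ[p^{\pm1}]$. By Lemma~\ref{lem:int} and (O1), the coefficients of $z^b/b!$ in $\Diff(T_\delta\gamma)$ lie in a fixed ring $\BZ[1/M]$. By Lemma~\ref{lem:denom} both sides vanish.
\end{proof}

The series $\Ft_1$ is invariant under the monodromy of $S$. Together with $\Diff(\alpha^2)=0$, this gives for $x,y\in H^2(S)$
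\begin{equation}\label{eq:monD}
\Diff(xy)=D_xD_y\Diff(F^2),\qquad\Diff(Q(x))=D_x\Diff(Q(F)),\qquad\Diff(x\delta)=D_x\Diff(F\delta).
\end{equation}
Starting from $\Diff(\eta)=0$, apply Proposition~\ref{prop:boot} to the following admissible classes, from left to right:
\[
\begin{array}{c|cccccc}
\gamma&\eta&Q(F)&F^2&WF&W\delta&Q(W)\\ \hline
\TT\gamma&0&0&0&-20F^2&-20F\delta&-20Q(F)\\
T_\delta\gamma&Q(F)&F^2&0&F\delta&\delta^2+(2n-2)WF&T_\delta Q(W)
\end{array}
\]
In each column the hypotheses hold by the previous columns and \eqref{eq:monD}. By Lemma~\ref{lem:span} we obtain $\Diff=0$ on $H^4(X)$, which is the genus $1$ part of Theorem~\ref{thm:crc}.

We also obtain $\Err=0$ on the first row, and by \eqref{eq:ErrA} on the last row. For $\alpha\in V$ we have $\Err(Q(\alpha))=0$ by monodromy. It remains to treat all products of two divisors. The form $a$ has weight $-10$ and index $n-1$, and $\frac{d}{d\A}a=0$. So \eqref{eq:mon}, \eqref{eq:monR} and the commutation relations (O3) give
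\[ \Err(xy)=D_xD_y\Err(F^2)+(x,y)\,\varepsilon_2+\big((x,F)D_y+(y,F)D_x\big)\varepsilon_3, \]
where $\varepsilon_2=\frac{db}{dG_2}-\rho_2+2a$ and $\varepsilon_3=-2a-\rho_3$. From $\Err(F^2)=\Err(\delta^2)=0$ we get $\varepsilon_2=0$. Then $\Err(WF)=0$ gives $\varepsilon_3=0$. Hence $\Err=0$ on $H^4(X)$, and statement (i) is proven.

\section{Holomorphic anomaly equations: genus two}\label{sec:two}

\subsection{Overview}
Let $n=2$. We express $F_2$ and $\Ft_2$ through the same relative invariants, and then finish the proofs.

\subsection{Degeneration along the exceptional divisor}

\begin{prop}\label{prop:two}
$F_2=\Ft_2$.
\end{prop}

\begin{proof}
Fix $d$. Deform $(S,W+dF)$ to a pair $(S,\beta)$ of Picard rank two on which $\beta$ is not a sum of two effective classes. We work in the fibers of a transversal family and count dimensions relative to $\BD$.

Let $\CD=\p(T_S)\subset X$ be the exceptional divisor. Deformation to the normal cone gives $X\rightsquigarrow X\cup_{\CD}\mathcal Y$, where $\mathcal Y\to S$ is a bundle of Hirzebruch surfaces $\mathbb F_2$. Contracting the $(-2)$-curves and passing to the canonical stack gives $[S^2/\mathfrak S_2]\rightsquigarrow X\cup_{\CD}\mathcal Y'$, where $\mathcal Y'\to S$ is a $\p(1,1,2)$-bundle. We apply the degeneration formula \cite{Li,AF} to both.

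A curve in $\mathcal Y$ or $\mathcal Y'$ of degree $\beta'$ over $S$ contributes $2\beta'$ to $\beta$. So $\beta'=0$, and exactly one vertex on $X$ carries $\beta$. Any other vertex on $X$ would have class $mA$ with $m\geq0$. It would need positive contact with $\CD$, but $\CD\cdot mA=-2m$. So there is only one vertex on $X$.

Consider a vertex on $\mathcal Y$ or $\mathcal Y'$ of genus $g'\leq2$, with contact partition $\mu$ of length $\ell$. The anticanonical class of the fiber surface is twice the relative divisor, and twisted markings have age one. So the vertex has virtual dimension
\[ 1-g'+|\mu|+\ell . \]
Its evaluation map lands in $\CD\times_S\cdots\times_S\CD$, which has dimension $2+\ell$. Its virtual class contains the factor $e(\mathbb E^\vee\otimes T_S)$, where $\mathbb E$ is the Hodge bundle. For $g'=2$ this factor is zero by Mumford's relations. For $g'=1$ it is $c_2(S)$. The pushforward is then supported in dimension $\ell<|\mu|+\ell$, so it vanishes. For $g'=0$ the dimension count forces $\mu=(1)$, and the pushforward is a multiple of $[\CD]$.

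Let $N_m$ be the genus $2$ invariant of $(X,\CD)$ in class $\beta-\frac m2A$ with $m$ simple contacts and no conditions; $m$ is even. We have shown that
\[ [F_2]_{q^d}=\sum_mN_m\frac{w^m}{m!},\qquad[\Ft_2]_{q^d}=\sum_mN_m\frac{\widetilde w^{\,m}}{m!}, \]
where $w$ and $\widetilde w$ are the series of vertices with $g'=0$ and $\mu=(1)$. They do not depend on $\beta$. The pair $(\mathbb F_2,\text{positive section})$ deforms to $(\p^1\times\p^1,\text{diagonal})$, where only the two rulings contribute. Hence
\[ w=(-p)^{-1/2}(1-p),\qquad w^2=-(p^{1/2}-p^{-1/2})^2 . \]

To find $\widetilde w^2$, run the same argument in genus $0$, for the class $\beta=B$ and two insertions $F^2$. The class $F^2$ is pulled back from the symmetric square and vanishes on its diagonal, so both markings lie on $X$. By \cite[Sec.~1]{O} we have $F_0(F^2,F^2)=-\Theta^2/\Delta$, whose $q^{-1}$-coefficient is $w^2$. So the corresponding orbifold series is $\widetilde w^2$. The two agree by Proposition~\ref{prop:wall} and the divisor equation. Thus $\widetilde w^2=w^2$.
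\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:crc}]
Section~\ref{sec:one} and Proposition~\ref{prop:two} prove Theorem~\ref{thm:crc}. For Theorem~\ref{thm:main} it remains to check statement (ii) of Proposition~\ref{prop:red}. By (O1), the series $F_2$ is even in $z$ and independent of $\A$. Hence
\[ F_2=\frac{\Theta^2}{\Delta(q)}\,(f_0\,\wp+f_1),\qquad f_0,f_1\in\BQ[[q]], \]
and $\Delta F_2=f_0+(f_1-2G_2f_0)z^2+O(z^4)$.

By Proposition~\ref{prop:two}, the coefficients of $z^0$ and $z^2$ in $F_2$ pair $I_S$ with cycles of double covers of genus $2$ curves. Disconnected covers contribute zero, since the standard class vanishes in genus $2$. The connected covers give algebraic cycles on $\Mbar_3$ and $\Mbar_4$, whose Chow rings are tautological \cite{CL}. By \cite{MPT}, the two coefficients lie in $\Delta^{-1}\QMod_6$ and $\Delta^{-1}\QMod_8$. So $f_0\in\QMod_6$ and $f_1\in\QMod_8$, that is $F_2\in\Delta^{-1}\QJac_{6,1}$.

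By (O3) and Propositions~\ref{prop:symHAE} and~\ref{prop:two},
\[ \frac d{dG_2}F_2=\partial F_2+2z^2F_2=\Ft_1(U). \]
The class $U$ has degree $3$ on $X\times X$, so each of its K\"unneth terms has a factor $1$ or a divisor. The string and divisor equations and Theorem~\ref{thm:crc} give $\Ft_1(U)=F_1(U)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:two}]
Only genus $0$ is left. There all tautological classes are sums of strata, and $H^*(S^{[2]},\BQ)$ is generated by divisors. So the WDVV, string and divisor equations express every series through those with at most three markings. Apply (O2) and (O4).
\end{proof}

\end{document}
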